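\documentclass[12pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{definition}{Definition}
\newtheorem{claim}{Claim}
\newtheorem*{restated}{Theorem \ref{thm:decomp}}

\newcommand{\OO}{\mathcal{O}}
\newcommand{\GG}{\mathcal{G}_{d,\kappa}}
\newcommand{\eps}{\varepsilon}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\greedy}{\mathsf{greedy}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\runin}[1]{\medskip\noindent\textbf{#1}}

\title{Weighted Approximation Schemes for Fat Objects\\ with Representation Oblivion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\textsc{Maximum Weight Independent Set} has a polynomial-time approximation scheme (PTAS) on intersection graphs of disks, and of fat objects in any fixed dimension, provided the objects are part of the input. We study the problem when only the graph is given. Recovering the objects is NP-hard, and the schemes known to work without them need either unit weights or objects of similar size.

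We remove both restrictions. For fat objects in $\mathbb{R}^d$ of arbitrary sizes and weights, we find a $(1-\eps)$-approximate solution deterministically in time $n^{\OO(\eps^{-(d+2)})}$ from the graph alone. To our knowledge, this is the first such PTAS even for disk graphs.

The algorithm computes no geometric information. It builds a short list of vertex sets such that every vertex lies in at most an $\eps$ fraction of them, and deleting any one of them leaves a graph with a tree decomposition whose bags have independence number $\OO(\eps^{-(d+2)})$. The same list gives schemes for \textsc{Minimum Weight Vertex Cover} and for maximum weight induced forests, bipartite subgraphs and planar subgraphs. All the algorithms are robust: on an arbitrary graph, they either meet their guarantee or correctly report that the graph is outside the class.
\end{abstract}

\section{Introduction and Motivation}

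Many graph algorithms need a witness of the structure they exploit, such as a modulator, a tree decomposition or a geometric representation. When the witness is hard to find, one would like to use only the fact that it exists. Raghavan and Spinrad~\cite{RS03} did this for maximum cliques in unit disk graphs. Jacob, Panolan, Raman and Sahlot~\cite{JPRS} did it for graphs with a small chordal vertex deletion set. They never look for the deletion set. Instead they construct a \emph{semi clique tree decomposition}, in which each bag consists of four cliques and a few further vertices.

We bring their approach to a question in geometric approximation. Erlebach, Jansen and Seidel~\cite{EJS} gave a PTAS for \textsc{Maximum Weight Independent Set} (MWIS) on disks of arbitrary radii, and Chan~\cite{Chan} gave one for fat objects in $\mathbb{R}^d$. Both algorithms lay shifted grids of many scales over the objects, so they need the objects as input. This is a real restriction, since recognizing disk graphs is NP-hard~\cite{HK} and a representation may need exponentially many bits~\cite{MM}.

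Two special cases have been freed from it. Nieberg, Hurink and Kern~\cite{NHK} handled arbitrary weights for objects of similar size. Chan and Har-Peled~\cite{CH} handled arbitrary sizes for unit weights. To the best of our knowledge, it has remained open whether a PTAS without the representation exists when both weights and sizes are arbitrary, even for disks. We show that it does.

\runin{Our Results:}
Let $\GG$ be the class of intersection graphs of $\kappa$-fat families in $\mathbb{R}^d$ (Definition~\ref{def:fat}). For suitable $\kappa$ it contains the intersection graphs of balls, of cubes and of convex bodies of bounded aspect ratio. The integers $d,\kappa\ge1$ are fixed throughout, and $\OO(\cdot)$ hides factors that depend on them.

\medskip
\noindent\fbox{\begin{minipage}{.96\textwidth}
\textsc{MWIS without a Representation}\\
\textbf{Input:} An $n$-vertex graph $G$ with non-negative vertex weights, and $\eps\in(0,1)$.\\
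\textbf{Task:} Find an independent set of weight at least $1-\eps$ times the optimum, or conclude that $G\notin\GG$.
\end{minipage}}

\begin{theorem}\label{thm:ptas}
\textsc{MWIS without a Representation} has a deterministic algorithm running in time $n^{\OO(\eps^{-(d+2)})}$.
\end{theorem}

The exponent has to grow with $1/\eps$ unless $\mathrm{FPT}=\mathrm{W[1]}$, already for unweighted unit disks~\cite{Marx}. We obtain similar schemes for \textsc{Minimum Weight Vertex Cover} and for a general family of induced subgraph problems. For graphs of bounded clique number, the running time in Theorem~\ref{thm:ptas} improves to $2^{\OO(\eps^{-(d+2)})}n^{\OO(1)}$.

\runin{Related Work:}
The ball-growing scheme of~\cite{NHK} relies on neighborhoods of bounded radius having bounded independence number. This fails as soon as one large disk meets many small ones. The local search of~\cite{CH} exchanges a bounded number of vertices at a time, whereas with weights one heavy object may have to be exchanged for very many light ones. The representation-free schemes of Har-Peled and Quanrud~\cite{HQ} for low-density graphs, and of Lokshtanov et al.~\cite{LPSXZ23} for vertex deletion in disk graphs, also concern unweighted problems.

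With weights and arbitrary sizes, elimination orders give constant-factor approximations from the graph alone~\cite{AADK,YB}. Recent schemes based on separators run in quasi-polynomial time: see Bonnet and Chang~\cite{BC} for MWIS, and Lokshtanov et al.~\cite{LPSXZ26} for vertex deletion in graphs excluding an induced minor. On certain sparse classes, the Sherali--Adams hierarchy approximates the optimum \emph{value} without a decomposition~\cite{MWZ}.

Dvo\v{r}\'ak~\cite{Dv16} abstracted the shifting technique as \emph{fractional fragility}. Galby, Munaro and Yang~\cite{GMY} extended this notion to tree decompositions whose bags have small independence number. They proved that intersection graphs of fat objects have the extended property and derived approximation schemes from it, but their decompositions are computed from the objects. Theorem~\ref{thm:decomp} below computes such decompositions from the graph.

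\runin{Our Techniques:}
Shifting deletes a light set of vertices and leaves a graph with a good tree decomposition. We regard that set as a hidden modulator and follow the plan of~\cite{JPRS}. They run the recursion of Robertson and Seymour~\cite{RS95} with separators made of two parts. The clique part is guessed, as is the partition of the current boundary, and the other part is found by maximum flow. Dallard et al.~\cite{DFGKM} developed a related recursion for bags of small independence number.

Our separators also have a guessed part and a flow part. Here the flow part can contain arbitrarily many vertices, so we delete it instead of putting it in a bag. The result is the following.

\begin{theorem}\label{thm:decomp}
There is a deterministic algorithm that, given a graph $G$ on $n\ge2$ vertices and $\eps\in(0,1)$, runs in time $n^{\OO(\eps^{-(d+2)})}$ and either concludes that $G\notin\GG$ or outputs sets $X_1,\dots,X_s\subseteq V(G)$, with $s=\OO(\eps^{-1}\log n)$, such that every vertex lies in at most $\eps s$ of them. For each $j$, it also outputs a tree decomposition of $G-X_j$ with independence number $\OO(\eps^{-(d+2)})$.
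\end{theorem}

The difficulty is to bound the total weight deleted. Deleting a $\delta$ fraction at each of $\log n$ levels forces $\delta\approx\eps/\log n$, which leads to quasi-polynomial time. Shifting avoids this because a grid rarely cuts objects much smaller than its cells, but we cannot see the sizes.

Our substitute is a partition into \emph{blocks}, computed by repeatedly removing greedy independent sets. Each block has bounded independence number and a \emph{rank}. At every step of the recursion, the blocks of highest rank move into the bag. The deleted weight is charged either to these blocks, or to the blocks of a single rank whose number is about to drop by a constant factor. The charges to any one block form a geometric series, whatever the depth of the recursion.

Several ingredients are standard. The geometry enters only through an elimination order~\cite{AADK,YB} and a random cube separator in the style of~\cite{MTTV,SW,Chan}, and the cube appears only in the analysis. Setting aside a few expensive vertices to obtain a cheap separator is an idea also found in~\cite{Dv22}. We use region growing~\cite{LR,GVY} and multiplicative weights~\cite{AHK} as well. The new parts are the blocks and the charging argument.

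\runin{Organization of the paper:}
Section~\ref{sec:prelim} fixes notation. Section~\ref{sec:decomp} proves Theorem~\ref{thm:decomp}. Section~\ref{sec:apps} derives Theorem~\ref{thm:ptas} and the other schemes.

\section{Preliminaries}\label{sec:prelim}

Let $G=(V,E)$ be a finite simple graph. For $Y\subseteq V$, we write $\alpha(Y)$ for the independence number of $G[Y]$, and $N(Y)$ for the set of vertices outside $Y$ with a neighbor in $Y$. For a weight function $w$, we put $w(Y)=\sum_{v\in Y}w(v)$.

An \emph{object} is a bounded subset of $\mathbb{R}^d$ with at least two points. Its \emph{size} is its diameter in the $\ell_\infty$ norm. All cubes are closed and axis-parallel, so an object of size $r$ is contained in a cube of side $r$.

\begin{definition}[Fat family]\label{def:fat}
A finite family of objects is \emph{$\kappa$-fat} if, for every $r>0$, no cube of side $r$ meets more than $\kappa$ pairwise disjoint objects of size at least $r$ from the family.
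\end{definition}

This condition is implied by the fatness of~\cite{Chan}. It restricts neither the sizes nor the number of objects containing a point. The class $\GG$ is closed under taking induced subgraphs.

\begin{definition}[Tree decomposition]
A \emph{tree decomposition} of $G$ is a tree with a \emph{bag} of vertices at each node, such that the two ends of every edge share a bag, and the nodes whose bags contain any given vertex form a non-empty subtree. Its \emph{independence number} is the largest $\alpha(B)$ over its bags $B$.
\end{definition}

\begin{proposition}[\cite{Yolov,DMS}]\label{prop:mwis}
Given a tree decomposition with independence number at most $k$ and at most $n$ nodes, MWIS can be solved in time $n^{\OO(k)}$.
\end{proposition}

\begin{proposition}[\cite{Lima}]\label{prop:cmso}
Fix $k$ and a $\mathrm{CMSO}_2$-definable graph class $\mathcal P$ of bounded chromatic number. Given a vertex-weighted graph and a tree decomposition with independence number at most $k$, an induced subgraph in $\mathcal P$ of maximum weight can be found in polynomial time.
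\end{proposition}

For a linear order on $V$, let $N^+[v]$ consist of $v$ and its later neighbors, and let $N^+[U]=\bigcup_{u\in U}N^+[u]$. The next fact is well known~\cite{AADK,YB}.

\begin{lemma}\label{lem:order}
In polynomial time we can find an order with $\alpha(N^+[v])\le\kappa$ for every $v\in V$, or conclude that $G\notin\GG$.
\end{lemma}

\begin{proof}
In a $\kappa$-fat family, a smallest object lies in a cube whose side is its size. Its closed neighborhood therefore has independence number at most $\kappa$. Find a vertex with the latter property by brute force, put it first, delete it, and repeat.
\end{proof}

We fix such an order. It need not agree with the sizes in any representation. For $Y\subseteq V$, let $\greedy(Y)$ be the independent set obtained by scanning $Y$ in this order and selecting each vertex that has no selected neighbor. Then
\begin{equation}\label{eq:greedy}
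Y\subseteq N^+[\greedy(Y)],\qquad\text{and}\qquad \alpha(N^+[U])\le\kappa|U|\ \text{ for every }U\subseteq V.
\end{equation}

We use the constants
\[
c=\frac1{3^d+1},\qquad \beta=16^d\kappa+1,\qquad \gamma=\frac d{d+1},\qquad \sigma=\frac{2d+1}{2d+3},\qquad \lambda=\frac{4\kappa\beta}{1-2^{\gamma/\sigma-1}}.
\]
Note that $\gamma<\sigma<1-\frac1{d+2}$.

\section{Tree Decompositions without a Representation}\label{sec:decomp}

Most of this section treats a single weight function $w\colon V\to\{1,2,\dots\}$. Our aim is a set $X$ of small weight and a tree decomposition of $G-X$. We first prove that good separators exist, then define blocks, and then give the two subroutines of the recursion.

\begin{lemma}\label{lem:random}
Let $G\in\GG$, and let $T$ be an independent set with $|T|>1/c$. There is a random partition $V=A_1\uplus S\uplus A_2$ such that
\begin{enumerate}
\item[(a)] there is never an edge between $A_1$ and $A_2$;
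\item[(b)] always $|T\cap A_i|\le(1-c)|T|$ for $i=1,2$;
\item[(c)] $\EE\,\alpha(Y\cap S)\le\beta\,\alpha(Y)^\gamma$ for every $Y\subseteq V$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix a representation and pick one point in each object of $T$. These points are distinct. Take a smallest cube containing at least $\lceil c|T|\rceil\ge2$ of them, and let it have center $o$ and side $2R>0$. The concentric cube $K$ of side $4R$ is a union of $3^d$ cubes of side less than $2R$, each containing fewer than $c|T|$ points. So more than $(1-3^dc)|T|=c|T|$ points lie outside $K$.

For $v\in V$, let $J_v$ be the smallest closed interval containing $\|z-o\|_\infty$ for all points $z$ of the object $v$. The length of $J_v$ is at most the size of $v$, and adjacent vertices have intersecting intervals. Choose $r$ uniformly from $[R,2R)$. Put $v$ in $A_1$, $S$ or $A_2$ according as $J_v$ lies below $r$, contains $r$, or lies above $r$. Then (a) holds. An object with a point in the inner cube is not in $A_2$, and an object with a point outside $K$ is not in $A_1$. This gives (b).

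For (c), let $a=\alpha(Y)\ge1$ and $h=\lceil a^{1/(d+1)}\rceil\le2a^{1/(d+1)}$. Call an object \emph{large} if its size is at least $R/(2h)$, and \emph{small} otherwise. Every object in $S$ meets $K$, and $K$ is a union of $(8h)^d$ cubes of side $R/(2h)$. Hence the large objects in $S$ have independence number at most $\kappa(8h)^d\le16^d\kappa a^\gamma$.

Let $Y_r$ be the set of small $v\in Y$ with $r\in J_v$. If $|r-r'|\ge R/h$, then $Y_r$ and $Y_{r'}$ are disjoint and non-adjacent. So for every $\xi\in[0,R/h)$ we have $\sum_{j=0}^{h-1}\alpha(Y_{R+\xi+jR/h})\le a$. Averaging over $\xi$ gives $\EE\,\alpha(Y_r)\le a/h\le a^\gamma$. Adding the two bounds proves (c).
\end{proof}

Property (c) concerns independence numbers. To apply it to weights, we write $w$ as a sum of independent sets. Define \emph{layers} $I_1,I_2,\dots$ by $I_i=\greedy(Y_i)$, where $Y_i$ is the set of vertices $v$ lying in fewer than $w(v)$ of $I_1,\dots,I_{i-1}$. Each vertex $v$ ends up in exactly $w(v)$ layers. If $\ell(v)$ is the index of its last layer, then $v\in Y_i$ precisely when $i\le\ell(v)$.

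\begin{definition}[Block]
The \emph{rank} of $v$ is the integer $g\ge0$ with $2^g\le\ell(v)<2^{g+1}$. The \emph{anchor} of $v$ is the first $u\in I_{2^g}$ with $v\in N^+[u]$. A \emph{block} is a maximal non-empty set of vertices with the same rank and the same anchor. The \emph{price} of a block of rank $g$ is $2^g$.
\end{definition}

The anchor exists by (\ref{eq:greedy}), because $v\in Y_{2^g}$. It need not belong to its block. The blocks can be computed in time polynomial in $w(V)$.

\begin{lemma}\label{lem:blocks}
The blocks have the following properties.
\begin{enumerate}
\item[(a)] Each block has independence number at most $\kappa$. Different blocks of the same rank have distinct, non-adjacent anchors.
\item[(b)] If all vertices of $Y$ have rank $g$, then $w(Y)\le2^{g+1}\alpha(Y)$.
\item[(c)] The total price of all blocks is at most $2\kappa\,w(V)$.
\end{enumerate}
\end{lemma}

\begin{proof}
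A block with anchor $u$ lies in $N^+[u]$, and the anchors of rank $g$ lie in the independent set $I_{2^g}$. This gives (a). In (b), the set $Y$ meets fewer than $2^{g+1}$ layers, each in at most $\alpha(Y)$ vertices, and $w(Y)=\sum_i|Y\cap I_i|$.

For $i\le j$ we have $I_j\subseteq Y_i\subseteq N^+[I_i]$, so $|I_j|\le\kappa|I_i|$. Therefore
\[
2^g|I_{2^g}|\le2\kappa\sum_{2^{g-1}<i\le2^g}|I_i|\qquad\text{for every }g\ge0.
\]
There are at most $|I_{2^g}|$ blocks of rank $g$, and $\sum_i|I_i|=w(V)$. Summing over $g$ gives (c).
\end{proof}

Let $G^+$ be obtained from $G$ by making every block a clique. It serves only to keep blocks together; $\alpha$ and $N$ always refer to $G$. For $C\subseteq V$, let $n_g(C)$ be the number of blocks of rank $g$ that meet $C$, and put
\[
\mu(C)=\max_g\,2^g\,n_g(C)^\sigma .
\]
The next lemma shows that $\mu(C)$ bounds the cost of separating $C$. Given a partition from Lemma~\ref{lem:random}, let $S_C$ be the set of vertices of $C$ that are in $S$ or have their anchor in $S$.

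\begin{lemma}\label{lem:cost}
For every non-empty $C\subseteq V$, the following hold.
\begin{enumerate}
\item[(a)] Every vertex of $C\setminus S_C$ lies in the same set $A_i$ as its anchor, and $G^+[C]-S_C$ has no edge between $A_1$ and $A_2$.
\item[(b)] $\EE\,w(S_C)\le\lambda\mu(C)$.
\end{enumerate}
\end{lemma}

\begin{proof}
A vertex is equal or adjacent to its anchor. If neither is in $S$, they are on the same side by Lemma~\ref{lem:random}(a). Every added edge of $G^+$ joins two vertices with the same anchor, so (a) follows.

Write $n_g=n_g(C)$ and $\mu=\mu(C)$. The vertices of rank $g$ in $C$ have independence number at most $\kappa n_g$. By Lemmas~\ref{lem:random}(c) and~\ref{lem:blocks}(b), those in $S$ have expected weight at most $2^{g+1}\beta(\kappa n_g)^\gamma$. The $n_g$ anchors of these vertices form an independent set, so in expectation at most $\beta n_g^\gamma$ of them are in $S$. Each of their blocks weighs at most $2^{g+1}\kappa$. Hence
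\[
\EE\,w(S_C)\le4\kappa\beta\sum_g2^gn_g^\gamma .
\]
If $n_g\ge1$, then $2^g\le\mu$ and $n_g\le(\mu/2^g)^{1/\sigma}$, so $2^gn_g^\gamma\le\mu\,(2^g/\mu)^{1-\gamma/\sigma}$. These bounds form a geometric series with sum at most $\mu/(1-2^{\gamma/\sigma-1})$.
\end{proof}

Fix a constant integer $t_0>1/c$ such that $3\beta(\kappa+1)a^\gamma\le ca/2$ for all $a\ge t_0$. Let $t\ge t_0$ be an integer to be chosen later, and put $k=\lceil2\kappa t/c\rceil$. The first subroutine keeps the independence number of the boundary at most $k$.

\begin{lemma}\label{lem:boundary}
Let $B,C\subseteq V$ be disjoint, with $C\ne\emptyset$ and $\alpha(B)\le k+\kappa t$. In time $n^{\OO(k)}$ we can either conclude that $G\notin\GG$, or find $Z\subseteq C$ such that every component $D$ of $G^+[C]-Z$ satisfies $\alpha(N(D)\cap B)\le k$. If $G\in\GG$, then $w(Z)\le3\lambda\mu(C)$.
\end{lemma}

\begin{proof}
Let $a=\alpha(B)$, and note that $a\le2k$. If $a\le k$, return $Z=\emptyset$.

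Otherwise, try every $U\subseteq B$ with $|U|\le a$, and put $\hat S=B\cap N^+[U]$. The graph $G[B\setminus\hat S]$ has at most $a$ components. Try every way of distributing them into two sets $B_1$ and $B_2$. Call the guess \emph{admissible} if $\alpha(B_i\cup\hat S)\le k$ for $i=1,2$.

For each admissible guess, use maximum flow to find a set $Z\subseteq C$ of minimum weight that meets every path of $G^+[C]$ from $N(B_1)\cap C$ to $N(B_2)\cap C$. The set $Z$ may contain ends of these paths. No component of $G^+[C]-Z$ has neighbors in both $B_1$ and $B_2$, so $Z$ has the required property. Return the lightest set found, and reject if no guess is admissible. All this takes time $n^{\OO(k)}$.

Now suppose $G\in\GG$. Apply Lemma~\ref{lem:random} to a maximum independent set $T$ of $G[B]$, which is allowed since $a>k\ge t_0$. By Markov's inequality, some outcome satisfies both
\[
w(S_C)\le3\lambda\mu(C)\qquad\text{and}\qquad b:=\alpha(B\cap S)\le3\beta a^\gamma .
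\]
Take $U=\greedy(B\cap S)$. By (\ref{eq:greedy}), we have $B\cap S\subseteq\hat S$ and $\alpha(\hat S)\le\kappa b$. Thus the sets $B_i=(B\cap A_i)\setminus\hat S$ form one of our guesses.

By Lemma~\ref{lem:random}(b), at least $ca$ vertices of $T$ lie outside $A_1$, so $|T\cap A_2|\ge ca-b$. There is no edge between $A_1$ and $A_2$, and hence $\alpha(B\cap A_1)\le a-(ca-b)$. It follows that
\[
\alpha(B_1\cup\hat S)\le(1-c)a+(\kappa+1)b\le\Bigl(1-\frac c2\Bigr)(k+\kappa t)\le k .
\]
The same holds for $B_2$, so the guess is admissible. A vertex of $C\setminus S_C$ adjacent to $B_i$ lies in $A_i$. By Lemma~\ref{lem:cost}(a), the set $S_C$ is therefore a feasible cut for this guess, and the returned set is no heavier.
\end{proof}

The second subroutine splits the blocks of one rank. There may be too many of them to guess their sides, so we use a linear program. Its rounding loses a factor logarithmic in the number of these blocks, and not in $n$.

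\begin{lemma}\label{lem:rank}
Let $C\subseteq V$ and let $g$ be a rank with $p=n_g(C)>1/c$. In polynomial time we can find $Z\subseteq C$ such that every component of $G^+[C]-Z$ meets at most $(1-c/2)p$ blocks of rank $g$. If $G\in\GG$, then $w(Z)\le(4\lambda/c)\ln(p+1)\,\mu(C)$.
\end{lemma}

\begin{proof}
Let $Q_1,\dots,Q_p$ be the non-empty intersections of $C$ with blocks of rank $g$. For $x\colon C\to\mathbb{R}_{\ge0}$, the length of a path is the sum of $x$ over all its vertices, including the ends. Let $\dist_x(i,j)$ be the least length of a path from $Q_i$ to $Q_j$ in $G^+[C]$, or $\infty$ if there is none. Consider the program
\[
\text{minimize }\sum_{v\in C}w(v)x(v)\quad\text{subject to}\quad\sum_{j=1}^p\min\{1,\dist_x(i,j)\}\ge cp\quad(1\le i\le p).
\]
With a variable for each minimum, this is a linear program whose constraints can be separated by shortest path computations. It is feasible, as $x\equiv1$ shows. Let $x$ be an optimal solution, of value $\Lambda$.

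Suppose $G\in\GG$. Apply Lemma~\ref{lem:random} to the $p$ anchors, and take an outcome with $w(S_C)\le\lambda\mu(C)$. If the anchor of $Q_i$ is in $S$, then $Q_i\subseteq S_C$, and every path starting in $Q_i$ meets $S_C$. If it is in $A_1$, then at least $cp$ of the sets $Q_j$ have their anchor outside $A_1$. By Lemma~\ref{lem:cost}(a), every path from $Q_i$ to such a $Q_j$ meets $S_C$. The case of $A_2$ is symmetric. So the indicator of $S_C$ is feasible, and $\Lambda\le\lambda\mu(C)$.

It remains to round $x$. Put $\rho=c/2$. The constraint for $i$ implies that
\begin{equation}\label{eq:near}
\text{at most $(1-c/2)p$ indices $j$ satisfy }\dist_x(i,j)<\rho .
\end{equation}
If $\Lambda=0$, then $x\equiv0$, and $Z=\emptyset$ works by (\ref{eq:near}). Assume $\Lambda>0$.

Start with $F=G^+[C]$ and $Z=\emptyset$. While some $Q_i$ meets $V(F)$, let $f(v)$ be the least length of a path in $F$ from $Q_i$ to $v$. For $r\in[0,\rho)$, define subsets of $V(F)$ by
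\[
D_r=\{v:f(v)\le r\},\qquad Z_r=\{v:f(v)-x(v)\le r<f(v)\}.
\]
Every neighbor of $D_r$ in $F$ lies in $Z_r$, and $Q_i\cap V(F)\subseteq D_r\cup Z_r$. Let
\[
\phi(r)=\frac\Lambda p+\int_0^rw(Z_\xi)\,d\xi\ \le\ \frac\Lambda p+\sum_{v\in D_r\cup Z_r}w(v)x(v).
\]
Since $\phi(\rho)\le\Lambda/p+\Lambda$, we have $\int_0^\rho w(Z_r)/\phi(r)\,dr=\ln(\phi(\rho)/\phi(0))\le\ln(p+1)$. Hence some $r\in[0,\rho)$ satisfies
\[
w(Z_r)\le\frac{\ln(p+1)}\rho\Bigl(\frac\Lambda p+\sum_{v\in D_r\cup Z_r}w(v)x(v)\Bigr).
\]
There are only $\OO(n)$ different pairs $(D_r,Z_r)$, so such an $r$ can be found. Add $Z_r$ to $Z$ and remove $D_r\cup Z_r$ from $F$.

There are at most $p$ rounds, and they remove disjoint sets. Thus $w(Z)\le2\Lambda\ln(p+1)/\rho$. A component of $G^+[C]-Z$ that meets some $Q_j$ is contained in one of the removed sets $D_r$. If this set was grown from $Q_i$, then $\dist_x(i,j)<\rho$. Now (\ref{eq:near}) completes the proof.
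\end{proof}

We can now carry out the recursion for one weight function.

\begin{lemma}\label{lem:one}
Given $G$, positive integer weights $w$ and $\delta\in(0,1)$, in time $n^{\OO(\delta^{-(d+2)})}\,w(V)^{\OO(1)}$ we can either conclude that $G\notin\GG$, or find a set $X$ with $w(X)\le\delta\,w(V)$ and a tree decomposition of $G-X$ with at most $n$ nodes and independence number $\OO(\delta^{-(d+2)})$.
\end{lemma}

\begin{proof}
Compute the order and the blocks once. We maintain a set $X$ of \emph{deleted} vertices, initially empty, and call $\mathsf{Decompose}(V,\emptyset)$. Every call $\mathsf{Decompose}(C,B)$ has a non-empty \emph{piece} $C$ and a \emph{boundary} $B$ disjoint from it. It satisfies two invariants.
\begin{itemize}
\item $\alpha(B)\le k$, and every vertex of $N(C)\setminus X$ lies in $B$.
\item If a block meets $C$, then all its undeleted vertices lie in $C$.
\end{itemize}

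\runin{Implementation of $\mathsf{Decompose}(C,B)$:}
\begin{enumerate}
\item Among the blocks meeting $C$, \emph{promote} $t$ of highest rank, or all of them if there are fewer. Let $H$ be the set of their vertices in $C$. Put $B'=B\cup H$ and $C'=C\setminus H$, and create a node with bag $B'$. If $C'=\emptyset$, stop.
\item Apply Lemma~\ref{lem:boundary} to $B'$ and $C'$, obtaining $Z_1$.
\item Choose a rank $g$ attaining the maximum in $\mu(C')$, and let $p=n_g(C')$. If $p>t$, apply Lemma~\ref{lem:rank} to $C'$ and $g$, obtaining $Z_2$. Otherwise let $Z_2=\emptyset$.
\item Add $Z_1\cup Z_2$ to $X$. For every component $D$ of $G^+[C']-(Z_1\cup Z_2)$, call $\mathsf{Decompose}(D,N(D)\cap B')$ and make its node a child of the current node.
\end{enumerate}

By Lemma~\ref{lem:blocks}(a), we have $\alpha(B')\le k+\kappa t\le2k$, so Step~2 is applicable. An undeleted neighbor of $D$ cannot lie in $C'\setminus D$, so it lies in $H$ or in $B$. Together with Lemma~\ref{lem:boundary}, this gives the first invariant for the recursive calls. The second holds because blocks are cliques of $G^+$.

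\begin{claim}
The nodes form a tree decomposition of $G-X$ with at most $n$ nodes and independence number at most $2k$.
\end{claim}

\begin{proof}
Every vertex leaves the pieces exactly once, by deletion or by promotion, and the bags contain only promoted vertices. Each call promotes at least one vertex, so there are at most $n$ nodes. If a bag contains $v$ and its node does not promote $v$, then the parent bag contains $v$. Hence the nodes containing $v$ form a subtree.

The ends of an edge $uv$ of $G-X$ stay in the same piece until one of them, say $u$, is promoted. If $v$ is not promoted in the same call, the first invariant puts $u$ in the boundary of every later piece containing $v$. In both cases, the bag that promotes $v$ contains $u$. The bound $2k$ was shown above.
\end{proof}

\begin{claim}\label{cl:charge}
If $G\in\GG$, then $w(X)=\OO(t^{-1/(d+2)})\,w(V)$.
\end{claim}

\begin{proof}
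We charge the weight deleted by each call to blocks, and measure each charge as a multiple of the price of the block. Consider a call with $C'\ne\emptyset$, so that $\mu(C')=2^gp^\sigma$.

\smallskip\noindent\textbf{Case 1: $p\le t$.}
The call deletes weight at most $3\lambda2^gt^\sigma$. A block of rank $g$ was left unpromoted, so exactly $t$ blocks were promoted, each of price at least $2^g$. Share the cost equally among them. Each pays at most $3\lambda t^{\sigma-1}=\OO(t^{-1/(d+2)})$ times its price. A block is promoted at most once, so it receives at most one such charge.

\smallskip\noindent\textbf{Case 2: $p>t$.}
By Lemmas~\ref{lem:boundary} and~\ref{lem:rank}, the call deletes weight $\OO(2^gp^\sigma\log p)$. Share the cost equally among the $p$ blocks of rank $g$ meeting $C'$. Each pays
\[
\OO(p^{\sigma-1}\log p)=\OO(p^{-1/(d+2)})
\]
times its price, because $1-\sigma>1/(d+2)$.

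Fix a block. By the second invariant, the calls whose pieces meet it lie on one path from the root. Let $p_1,p_2,\dots$ be the values of $p$ at the successive calls that charge it in Case~2. Each of these calls splits the rank of this block, and pieces only shrink. Lemma~\ref{lem:rank} therefore gives $p_{i+1}\le(1-c/2)p_i$. All the $p_i$ exceed $t$, so $\sum_ip_i^{-1/(d+2)}=\OO(t^{-1/(d+2)})$.

\smallskip
Altogether, every block pays $\OO(t^{-1/(d+2)})$ times its price. The claim follows from Lemma~\ref{lem:blocks}(c).
\end{proof}

Choose $t=\Theta(\delta^{-(d+2)})$ large enough for Claim~\ref{cl:charge} to give $w(X)\le\delta\,w(V)$. If a subroutine rejects, or if the final set $X$ is heavier than this, we conclude that $G\notin\GG$.

\runin{Running time analysis:}
The layers and blocks take time polynomial in $w(V)$. There are at most $n$ calls, and each takes time $n^{\OO(k)}$ with $k=\OO(t)$, up to a factor polynomial in $\log w(V)$.
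\end{proof}

It remains to pass from one weight function to all vertices at once. We recall the statement.

\begin{restated}
There is a deterministic algorithm that, given a graph $G$ on $n\ge2$ vertices and $\eps\in(0,1)$, runs in time $n^{\OO(\eps^{-(d+2)})}$ and either concludes that $G\notin\GG$ or outputs sets $X_1,\dots,X_s\subseteq V(G)$, with $s=\OO(\eps^{-1}\log n)$, such that every vertex lies in at most $\eps s$ of them. For each $j$, it also outputs a tree decomposition of $G-X_j$ with independence number $\OO(\eps^{-(d+2)})$.
\end{restated}

\begin{proof}
Let $\delta=\eps/3$ and $s=\lceil\delta^{-1}\ln n\rceil$. Start with $w\equiv1$. For $j=1,\dots,s$, obtain $X_j$ and its decomposition from Lemma~\ref{lem:one}, and then double the weight of every vertex of $X_j$. Reject if any application of the lemma rejects.

Each round multiplies $w(V)$ by at most $1+\delta$. So throughout, $w(V)\le ne^{\delta s}\le3n^2$, which gives the running time. A vertex lying in $q$ of the sets has final weight $2^q\le ne^{\delta s}\le e^{2\delta s}$. Hence $q\le2\delta s/\ln2\le\eps s$.
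\end{proof}

\section{Approximation Schemes with Representation Oblivion}\label{sec:apps}

The sets of Theorem~\ref{thm:decomp} do not depend on the weights of the problem being solved. So those weights may be arbitrary non-negative rationals, and we suppress the polynomial dependence on their bit length.

\begin{proof}[Proof of Theorem~\ref{thm:ptas}]
Apply Theorem~\ref{thm:decomp}. Solve MWIS exactly on each $G-X_j$ by Proposition~\ref{prop:mwis}, and return the best solution. Let $w$ be the input weights and $O$ an optimal solution in $G$. Then $\sum_jw(O\cap X_j)\le\eps s\,w(O)$. So for some $j$, the independent set $O\setminus X_j$ of $G-X_j$ has weight at least $(1-\eps)w(O)$.
\end{proof}

\begin{corollary}
\textsc{Minimum Weight Vertex Cover} on $\GG$ has a $(1+\eps)$-approximation in time $n^{\OO(\eps^{-(d+2)})}$ that needs no representation.
\end{corollary}

\begin{proof}
By the theorem of Nemhauser and Trotter~\cite{NT}, it suffices to treat an induced subgraph in which every vertex cover has at least half of the total weight. There, the maximum weight of an independent set is at most the minimum weight of a vertex cover. So the complement of a $(1-\eps)$-approximate independent set is a $(1+\eps)$-approximate vertex cover.
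\end{proof}

\begin{corollary}
Let $\mathcal P$ be a hereditary $\mathrm{CMSO}_2$-definable class of bounded chromatic number. Finding an induced subgraph in $\mathcal P$ of maximum weight has a PTAS on $\GG$ that needs no representation.
\end{corollary}

\begin{proof}
Repeat the proof of Theorem~\ref{thm:ptas} with Proposition~\ref{prop:cmso}. The set $O\setminus X_j$ is feasible because $\mathcal P$ is hereditary.
\end{proof}

Examples of such classes are forests, bipartite graphs, planar graphs and $q$-colorable graphs for fixed $q$. Our last corollary covers, in particular, the low-density graphs of~\cite{HQ}.

\begin{corollary}
For graphs whose clique number is bounded by a constant, the decompositions in Theorem~\ref{thm:decomp} have bags of size $\OO(\eps^{-(d+2)})$, and the algorithms of Theorems~\ref{thm:ptas} and~\ref{thm:decomp} can be implemented in time $2^{\OO(\eps^{-(d+2)})}n^{\OO(1)}$.
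\end{corollary}

\begin{proof}
By Ramsey's theorem, each set $N^+[v]$ has bounded size. So (\ref{eq:greedy}) gives $|Y|=\OO(\alpha(Y))$ for every $Y\subseteq V$, and all bags have size $\OO(k)$. The guesses and tests of Lemma~\ref{lem:boundary}, and the dynamic program for MWIS, then range over $2^{\OO(k)}$ subsets of a bag. All other steps take polynomial time.
\end{proof}

\section{Conclusion}

Weighted independent sets of fat objects can be approximated to any fixed accuracy in polynomial time without knowing the objects. The proof uses the geometry only through Lemmas~\ref{lem:order} and~\ref{lem:random}, so it applies to any graph class with these two properties.

Two questions remain. First, our exponent $\OO(\eps^{-(d+2)})$ is larger than the exponent $\OO(\eps^{-(d-1)})$ that is achievable when the objects are given~\cite{Chan}. We do not know whether the gap can be closed. Second, we have no analogue of Lemma~\ref{lem:random}(c) for pseudo-disks, and our methods do not give a PTAS for weighted independent sets in that class.

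\end{document}
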